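# The optimal order of the constant in the quantitative isoperimetric inequality in convex cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the strong (Fusco–Julin) form of the quantitative isoperimetric inequality in every convex cone, with or without a homogeneous concave weight. The constant is an absolute multiple of $N/\kappa$, where $N$ is the effective dimension and $\kappa$ is computed from off-centre balls. Up to an absolute factor and an additive $N$, this is the best constant in the theorem of Figalli and Indrei for each cone. In $\mathbb R^n$ it follows that the best constants in the Fusco–Maggi–Pratelli and Fusco–Julin inequalities grow exactly linearly in $n$.

## 1. Introduction

Let $n\ge2$, let $\mathcal C\subset\mathbb R^n$ be a nonempty open convex cone, and let $L=\overline{\mathcal C}\cap(-\overline{\mathcal C})$. The weight $w$ is either a positive constant (then $\alpha=0$), or $w=h^\alpha$ with $\alpha>0$ and $h:\mathcal C\to(0,\infty)$ concave and $1$-homogeneous. Put
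$$N=n+\alpha,\qquad K=B_1\cap\mathcal C,\qquad m(E)=\int_Ew\,dx,\qquad P(E)=\int_{\partial^*E\cap\mathcal C}w\,d\mathcal H^{n-1}.$$
We multiply $w$ by a constant so that $m(K)=1$. The isoperimetric inequality of Lions–Pacella [LP] and Cabré–Ros-Oton–Serra [CRS] states that
$$\mu(E):=\frac{P(E)}{N\,m(E)^{1-1/N}}-1\ge0 .$$
For $m(E)=1$ and $z\in L$ define
$$\mathcal A_z(E)=m\big(E\,\Delta\,(K+z)\big),\qquad \beta_z(E)^2=\frac1{2N}\int_{\partial^*E\cap\mathcal C}\Big|\nu_E-\frac{x-z}{|x-z|}\Big|^2w\,d\mathcal H^{n-1}.$$
Let $\mathcal A=\inf_{z\in L}\mathcal A_z$. Sets of other masses are first rescaled. Let $S=S(\mathcal C,w)$ be the least constant such that $\mathcal A(E)^2\le S\mu(E)$ for all $E$.

Throughout, $\lesssim$, $\asymp$ and $O(\cdot)$ hide **absolute** constants, independent of $n$, $\alpha$, $\mathcal C$ and $w$.

### Previous results

- In $\mathbb R^n$, Fusco, Maggi and Pratelli [FuMP] proved $S<\infty$. Figalli, Maggi and Pratelli [FiMP] proved $S\lesssim n^{17}$, which is the best explicit bound I know for general sets. Smaller powers are known for convex sets; see [H].
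- Figalli and Indrei [FI] proved $S<\infty$ for every convex cone with constant weight, and showed that $S$ cannot be bounded in terms of $n$ alone. Cinti, Glaudo, Pratelli, Ros-Oton and Serra [CGPRS] proved $S<\infty$ with weights. Neither paper determines the size of $S$.
- Fusco and Julin [FJ] proved the strong form $\inf_z(\mathcal A_z^2+\beta_z^2)\le C(n)\mu$ in $\mathbb R^n$. See [HL, GMR] for recent work on direct proofs and computable constants.
- Carazzato, Pascale and Pozzetta [CPP] proved the strong form in unweighted, piecewise $C^2$ convex cones. Their constant depends on the constant of [FI] and on an $\varepsilon$-regularity threshold of the cone.
- For the Sobolev inequality in $\mathbb R^n$, the optimal dimensional order of the stability constant is known for $p=2$ [DEFFL] and for each fixed $p>1$ [ZZ]. These results do not cover the isoperimetric case $p=1$.

### New results

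For $|y|<1$ let
$$K_y=B_1(y)\cap\mathcal C,\qquad W(y)=m(K_y)^{1/N},\qquad R(y)=2\mu(K_y)+(W(y)-1)^2 .$$
Let $\sigma$ be the probability measure on $\mathbb S^{n-1}\cap\mathcal C$ proportional to $w\,d\mathcal H^{n-1}$. Define
$$\kappa=\inf\Big\{\frac{R(y)}{|y|^2}:\ y\perp L,\ 0<|y|\le\frac1{4\sqrt N}\Big\},\qquad \kappa_0=1-N\max_{e\perp L,\ |e|=1}\operatorname{Var}_\sigma(e\cdot\theta).$$
If $\mathcal C=\mathbb R^n$, set $\kappa=\kappa_0=1$.

**Theorem 1.** *There is an absolute constant $C_0$ with the following property. For every $(\mathcal C,w)$ as above and every $E\subset\mathcal C$ with $m(E)=1$ and $P(E)<\infty$, there is $z\in L$ such that*
$$\mathcal A_z(E)^2+\beta_z(E)^2\le C_0\,\frac N\kappa\,\mu(E).$$

**Theorem 2 (optimality).** *For every $(\mathcal C,w)$ we have $N+S\asymp N/\kappa$. If $L\ne\{0\}$ or $\kappa_0\le9/10$, then $S\asymp N/\kappa$. If $L\neq\{0\}$, the best constant for $\inf_z\beta_z^2$ alone is also $\gtrsim N$.*

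**Theorem 3 (size of $\kappa$).** *We have $0<\kappa_0\le1$ and $\kappa_0/\log^4(2/\kappa_0)\lesssim\kappa\le\kappa_0$.*

The strong form is new for weights and for cones that are not piecewise $C^2$, even without control of the constant. The size of the constant is new even in $\mathbb R^n$, where $S\asymp n$. Further examples are in Section 7. For line-free cones with $\kappa_0>9/10$ we obtain $S\lesssim N$, but we do not determine the order of $S$ in $N$.

### Method

We minimise the deficit minus a small multiple of a smooth asymmetry, as in the selection principle [CL]. We then study the minimiser through its second variation, as Barchiesi, Brancolini and Julin [BBJ] did in Gauss space. The second variation gives a Poincaré inequality on the boundary of the minimiser, with constant $4/N$.

Testing with parallel surfaces shows that the boundary is nearly umbilic. This is the stability argument of [BdC, W], used for cones in [RR, CaR]. Together, the two facts show that the minimiser is close to a ball. We locate its centre by using the Wulff inequalities of all the sets $K_y$ at once; the case $y=0$ is the starting point of [FI].

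### Conventions

Write $r=|x|$, $\theta=x/r$, $\Sigma=\partial^*E\cap\mathcal C$ and $\nu=\nu_E$. Integrals over $E$ and $\Sigma$ include the weight. The symbols $\mathbb E$ and $\operatorname{Var}$ refer to the probability measure $P(E)^{-1}w\,\mathcal H^{n-1}|_\Sigma$. The variance of a vector is the sum of the variances of its coordinates.

The letter $\xi$ always denotes a unit vector of $L$. The weight is nondecreasing in the directions of $\overline{\mathcal C}$, hence constant along $L$. In the coordinates $(r^N,\theta)$, the measure $m$ is the product of Lebesgue measure and $\sigma$. Gaussian integration gives
$$\int(\xi\cdot\theta)^2d\sigma=\frac1N,\qquad\int(\xi\cdot\theta)^4d\sigma=\frac3{N(N+2)}.\tag{1.1}$$

We use the divergence theorem in the forms
$$\int_\Sigma\psi\,x\cdot\nu=\int_E(N\psi+x\cdot\nabla\psi),\qquad\int_\Sigma\psi\,\xi\cdot\nu=\int_E\partial_\xi\psi.\tag{1.2}$$
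Here $\psi$ is locally Lipschitz away from $0$, the vector field is bounded by a multiple of $1+r$, and the integrands are integrable. There is no term on $\partial\mathcal C$, as one sees by using cutoffs that are constant along rays, respectively along $L$.

We also use the Borell–Brascamp–Lieb inequality [G]. If $h_i\ge0$ and $h_3(x+x')\ge h_1(x)+h_2(x')$ for all $x\in F$, $x'\in F'$, then, with Lebesgue integrals,
$$\Big(\int_{F+F'}h_3^\alpha\,dx\Big)^{1/N}\ge\Big(\int_Fh_1^\alpha\,dx\Big)^{1/N}+\Big(\int_{F'}h_2^\alpha\,dx\Big)^{1/N}.\tag{1.3}$$
For $\alpha=0$ this is the Brunn–Minkowski inequality.

## 2. Off-centre balls: proofs of Theorems 2 and 3

The radial function of $K_y$ is $\rho_y=y\cdot\theta+\sqrt{1-|y|^2+(y\cdot\theta)^2}$, and $W^N=\int\rho_y^Nd\sigma$. So $W$ is smooth and $|W(y)-1|\le|y|$. It is concave by (1.3). Differentiating $m(B_t(y)\cap\mathcal C)=t^NW(y/t)^N$ at $t=1$ gives $P(K_y)$, and hence
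$$\mu(K_y)=W(y)-y\cdot\nabla W(y)-1 .$$
For $|y|\le1/4$ and $0\le t\le1$, concavity gives
$$\mu(K_{ty})\le\mu(K_y)\le2W(y)-W(0)-W(2y)\le1\tag{2.1}$$
and $|W(ty)-1|\le|W(y)-1|+\mu(K_y)$. Therefore
$$R(ty)\le2R(y).\tag{2.2}$$

**Lemma 2.1.** *Let $s$ be a random variable in $[-1,1]$ such that $(1-s^2)\psi'(s)-(N-1)s\psi(s)$ has mean zero for every polynomial $\psi$. Then both $1$ and $-1$ lie in the support of $s$.*

*Proof.* The moments satisfy $m_1=0$ and $km_{k-1}=(N-1+k)m_{k+1}$. So the odd moments vanish, the law is symmetric, and $m_{2k+2}/m_{2k}\to1$. ∎

**Proof of Theorem 3.** For $u\in C^1(\mathbb S^{n-1})$, expansion in polar coordinates gives
$$\mu(\{r<1+tu\}\cap\mathcal C)=\frac{t^2}2\,q(u)+o(t^2),\qquad q(u)=\int|\nabla u|^2d\sigma-(N-1)\operatorname{Var}_\sigma u.\tag{2.3}$$
Hence $q\ge0$. Let $e$ be a unit vector, $s=e\cdot\theta$ and $\bar s=\int s\,d\sigma$. Then
$$1-N\operatorname{Var}_\sigma s=q(s)+\bar s^2 .$$
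If this vanishes, then $\bar s=0$ and $s$ lies in the kernel of $q$. Lemma 2.1 then gives $\pm e\in\overline{\mathcal C}$, that is, $e\in L$. Thus $\kappa_0>0$.

We next use the standard argument for exponential integrability [GM]. Put $\Lambda(t)=\int\exp(t(s-\bar s))\,d\sigma$. The inequality $q(\exp(ts/2))\ge0$ gives
$$\Lambda(t)\le\Big(1-\frac{t^2}{4(N-1)}\Big)^{-1}\Lambda(t/2)^2\qquad(|t|\le\sqrt N).$$
Iterating,
$$\int\exp\big(\sqrt N|s-\bar s|\big)\,d\sigma\lesssim1.\tag{2.4}$$

For complex $t$ with $|t|\le1/(4\sqrt N)$ we have $\log\rho_{te}=ts+O(|t|^2)$. By (2.4),
$$\exp(-Nt\bar s)\,\rho_{te}^N=1+Nt(s-\bar s)+O(N|t|^2)\quad\text{in }L^1(\sigma).\tag{2.5}$$
So there is an absolute $\delta\in(0,1)$ such that $W(te)$ extends holomorphically to $|t|\le2\delta/\sqrt N$, with $W(te)=1+t\bar s+O(|t|^2)$. By Cauchy's estimate, $R(te)$ is holomorphic and $O(|t|^2)$ for $|t|\le\delta/\sqrt N$. Direct expansion gives $W(te)=1+t\bar s-q(s)t^2/2+o(t^2)$. Hence $R(te)/t^2\to1-N\operatorname{Var}_\sigma s$ as $t\to0$, which proves $\kappa\le\kappa_0$.

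Fix $0<t\le1/(4\sqrt N)$ and put $F(\zeta)=R(\delta t\zeta e)/t^2$. Then $|F|\lesssim1$ for $|\zeta|\le4$, and $0\le F\le2R(te)/t^2$ on $[0,1]$ by (2.2). The Taylor polynomial $F_d$ of degree $d\ge2$ is within $O(2^{-d})$ of $F$ on $[0,1]$. Markov's inequality $|F_d''(0)|\le4d^4\max_{[0,1]}|F_d|$ yields
$$1-N\operatorname{Var}_\sigma s\lesssim d^4\Big(\frac{R(te)}{t^2}+2^{-d}\Big).\tag{2.6}$$
Thus $\kappa_0\lesssim d^4(\kappa+2^{-d})$. Take $d$ to be a large absolute multiple of $\log(2/\kappa_0)$. ∎

**Proof of Theorem 2, assuming Theorem 1.** Only the lower bounds need proof. Suppose $E$ has unit mass and is invariant under the reflection that is $-I$ on $L$ and $I$ on $L^\perp$. Then $\mathcal A_z=\mathcal A_{-z}$, and by convexity of $K$,
$$m(K\Delta(K+z))\le m((K-z)\Delta(K+z))\le2\mathcal A_z .$$
Hence $\mathcal A\ge\mathcal A_0/3$. This applies to all the sets used below to bound $S$.

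Let $e\perp L$ satisfy $N\operatorname{Var}_\sigma s\ge1/10$. By (2.4) and the inequality $\|u\|_1\ge\|u\|_2^3/\|u\|_4^2$, we have $\|s-\bar s\|_1\gtrsim N^{-1/2}$. By (2.5), there is an absolute $\delta'\in(0,1)$ such that
$$3\mathcal A(K_{te})\ge\big\|\rho_{te}^N/W(te)^N-1\big\|_{L^1(\sigma)}\gtrsim\sqrt N\,t\qquad(0<t\le\delta'/\sqrt N).\tag{2.7}$$

Suppose $\kappa$ is below a small absolute constant. Choose $e\perp L$ and $0<t\le1/(4\sqrt N)$ with $R(te)\le2\kappa t^2$. Then (2.6), with $d$ a large absolute constant, gives $N\operatorname{Var}_\sigma s\ge1/2$. By (2.1) and (2.7), the set $K_{\delta'te}$ has $\mu\le\kappa t^2$ and $\mathcal A^2\gtrsim Nt^2$. So $S\gtrsim N/\kappa$. For the remaining values of $\kappa$ we have $N/\kappa\asymp N$. This proves the first claim.

For the second claim it remains to show $S\gtrsim N$. If $\kappa_0\le9/10$, use (2.7) and $\mu(K_{te})=O(t^2)$. If $L\ne\{0\}$, use (2.3) with $u=(\xi\cdot\theta)^2$. Then $\mu\le2t^2/N+o(t^2)$ and $\mathcal A_0=t\|Nu-1\|_1+o(t)$. Moreover $\|Nu-1\|_1\gtrsim1$ by (1.1) and (2.4).

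For the last claim take two copies of $2^{-1/N}K$, far apart along $L$. Their union has $\mu=2^{1/N}-1\le1/N$. Every $z$ is far from one of the copies, and that copy contributes at least $\frac12-o(1)$ to $\beta_z^2$. ∎

## 3. A smooth asymmetry

Let $G(x,V)=-V^{-1}\exp(-r^N/V)$. For a function $0\le f\le1$ with $V=\int f\,dm\in(0,\infty)$, define
$$D_z(f)=1-\exp(-1)+\int f(x)\,G(x-z,V)\,dm,\qquad\mathcal D(f)=\min_{z\in L}D_z(f).$$
We identify sets with their indicator functions. The minimum is attained, since the integral is negative and tends to $0$ as $|z|\to\infty$. The functional $\mathcal D$ is invariant under dilations and under translations along $L$. It is Lipschitz in $L^1(m)$ as long as $V$ stays in a compact subset of $(0,\infty)$. If $V=1$, then
$$D_0(f)=\int|f-1_K|\,k\,dm,\qquad k=|\exp(-1)-\exp(-r^N)|\asymp1-\min(r,1/r)^N.\tag{3.1}$$
In particular $0\le\mathcal D\le1$.

**Lemma 3.1.** *If $V=1$, then $\|f-1_{K+z}\|_{L^1(m)}^2\lesssim D_z(f)$. If $m(E)=1$ and $P(E)<\infty$, then*
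$$D_z(E)/N\lesssim\beta_z(E)^2\lesssim\mu(E)+D_z(E).$$

*Proof.* We may take $z=0$. Put $t=\|f-1_K\|_1\le2$. The shell $|r^N-1|<t/4$ has measure $t/2$, and $k\gtrsim t$ outside it. This proves the first claim.

As in [FJ], (1.2) with $\psi=1/r$ gives
$$\beta_0^2=\mu+\frac{N-1}N\int_{E\Delta K}\Big|\frac1r-1\Big|.$$
The lower bound follows from $k\lesssim N|1/r-1|$. For the upper bound, note that $1-1/r\lesssim k$ for $r>1$. For $r<1$ we have $1/r-1=(1-r)+(1-r)^2/r$ and $1-r\lesssim k$. So it remains to bound $\int_{K\setminus E}(1-r)^2/r$.

The isoperimetric inequality gives $P(E\cup tK)\ge N$. Hence, for almost every $t$,
$$P(E;B_t)\le N\mu+\int_{(\mathcal C\cap\partial B_t)\setminus E}w\,d\mathcal H^{n-1}.$$
Multiply by $2(1-t)$ and integrate over $(0,1)$ to get $\int_\Sigma(1-r)_+^2\le N\mu+2\int_{K\setminus E}(1-r)$. Now apply (1.2) with $\psi=(1-r)_+^2/r$ to $K$ and to $E$, and subtract:
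$$(N-1)\int_{K\setminus E}\frac{(1-r)^2}r\le\int_\Sigma(1-r)_+^2+2\int_{K\setminus E}(1-r)\le N\mu+O(D_0).\qquad∎$$

For $V\in[1/2,2]$ we have $G_r\ge0$ and
$$(r^{-1}+r^2)\,G_r\lesssim N\exp(-r^N/4),\qquad|G_{rr}|\lesssim N^2\exp(-r^N/4).\tag{3.2}$$
Also $\nabla\partial_\xi G=G_{rr}(\xi\cdot\theta)\theta+r^{-1}G_r\,(\xi-(\xi\cdot\theta)\theta)$. With (1.1), this gives the following bounds in $L^2(m)$:
$$\|\partial_\xi G\|_2^2\lesssim N,\qquad\|\partial_\xi^2G\|_2^2\lesssim N^2,\qquad\|\nabla\partial_\xi G\|_2^2\lesssim N^3.\tag{3.3}$$

**Lemma 3.2.** *There is an absolute $d_1>0$ such that, if $V\in[1/2,2]$ and $\mathcal D(f)\le d_1$, then $z\mapsto D_z(f)$ has a unique minimum point in $L$. The Hessian $M$ at that point satisfies $M\ge(N/8)I$.*

We call this point the *centre* of $f$.

*Proof.* By scaling, it suffices to take $V=1$ and prove $M\ge(N/4)I$. Let $z_1,z_2$ be minimum points, possibly equal, and let $z\in[z_1,z_2]$. Since $(K+z_1)\cap(K+z_2)\subset K+z$, Lemma 3.1 gives $\|f-1_{K+z}\|_1\lesssim\sqrt{d_1}$. By (1.1) and (1.2), $\int_K\partial_\xi^2G=N\exp(-1)$. Cauchy–Schwarz and (3.3) now give
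$$\partial_\xi^2D_z(f)\ge N\exp(-1)-O(Nd_1^{1/4})\ge N/4$$
for small $d_1$. Strict convexity on the segment forces $z_1=z_2$. ∎

## 4. Locating a nearly spherical set

Given $c\in[1,2]$ and a vector $p$ with $|p|\le1$, define the convex function
$$\Phi(y)=c\,(1+y\cdot p)-W(y),\qquad|y|<1.$$

**Lemma 4.1.** *Suppose $\Phi\ge0$.*

*(a) If $y\perp L$ and $|y|\le1/(2\sqrt N)$, then $\kappa|y|^2\lesssim(c-1)+\Phi(y)+(y\cdot p)^2$.*

*(b) If $e\cdot p\le0$ for some unit vector $e\in\overline{\mathcal C}\cap L^\perp$, then $\kappa\lesssim N(c-1)$.*

*Proof.* (a) We have $\Phi(0)=c-1$ and $\Phi\le4$. By (2.1),
$$\mu(K_{y/2})\le\Phi(0)+\Phi(y)-2\Phi(y/2)\le\Phi(0)+\Phi(y).$$
Also $|W(y/2)-1|\le\Phi(0)+|y\cdot p|+\Phi(y/2)$, and $2\Phi(y/2)\le\Phi(0)+\Phi(y)$. Insert these bounds in $\kappa|y|^2/4\le R(y/2)$.

(b) Put $y=e/(2\sqrt N)$. Since $K+y\subset K_y$ and $w$ is nondecreasing along $e$, we have $W(y)\ge1$. So $0\le\Phi(y)\le c-1+c\,y\cdot p$. Hence $\Phi(y)$ and $|y\cdot p|$ are at most $c-1$, and (a) applies. ∎

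In the rest of this section, $m(E)=1$, $\mathbb E|x|^2<\infty$, $c=1+\mu(E)\le2$ and $p=\mathbb E\nu$. By (1.2),
$$\mathbb E[c\,x\cdot\nu]=1.\tag{4.1}$$
For $z\in L$ put $Y_z=N\,\mathbb E|c(x-z)-\nu|^2$. Since $|\theta-\nu|\le2|cx-\nu|$, Lemma 3.1 gives
$$\mathcal A_z^2\lesssim D_z\lesssim Y_z.\tag{4.2}$$

**Lemma 4.2.** *For $|y|\le1/2$ we have $\Phi(y)+(y\cdot p)^2\lesssim\mathbb E|cx-\nu-y|^2$.*

*Proof.* By (4.1), $y\cdot p=-\mathbb E[\nu\cdot(cx-\nu-y)]$. This bounds the second term.

Let $g$ be the gauge of $B_1(y)$, which is $2$-Lipschitz, and let $Z=x/g(x)$. Among sets of unit mass, $\int_E1/g$ is largest for the sublevel set $K_y/W(y)$. So (1.2) gives
$$Nc\,\mathbb E[Z\cdot\nu]=(N-1)\int_E\frac1g\le NW(y).$$
Since $|Z-y|=1$, it follows that
$$\Phi(y)\le c\,\mathbb E[1-(Z-y)\cdot\nu]=\frac c2\,\mathbb E|Z-y-\nu|^2 .$$
Finally $g(y+\nu)=1$, so $|Z-cx|=|Z|\,|1-g(cx)|\le3|cx-\nu-y|$. ∎

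**Lemma 4.3.** *There is an absolute $d_2>0$ with the following property. Suppose $N\mu(E)\le d_2$, $D_0(E)\le d_2$, and*
$$N\operatorname{Var}\phi\le4\,\mathbb E|\nabla^\Sigma\phi|^2\tag{4.3}$$
*for all bounded $\phi\in C^1(\mathbb R^n)$ with bounded gradient. Then $Y_0\le1/4$.*

*Proof.* Let $\zeta=N(c^2r^2-1)$. By (4.1), $\mathbb E\zeta=Y_0$. We have $|\nabla^\Sigma\zeta|\le2Nc|cx-\nu|$, so (4.3) and truncation give $\operatorname{Var}\zeta\le64Y_0$. Let $\eta\in(0,1/4]$. If the event $\{\zeta>\eta\}$ has probability at most $\eta$, then
$$Y_0\le\eta+\sqrt\eta\,(Y_0^2+64Y_0)^{1/2},$$
and so $Y_0\lesssim\eta$. Fix an absolute $\eta$ for which this gives $Y_0\le1/4$.

It remains to bound the probability. Apply (1.2) with $\psi=\min(1,r^{-N})$. This gives $m(E\cap K)\le c\,\mathbb E\min(1,r^{1-N})$, and hence
$$\mathbb E(1-r^{1-N})_+\le\mu+\mathcal A_0\lesssim\sqrt{d_2}.$$
On $\{\zeta>\eta\}$ we have $r^{1-N}\le\exp(d_2-\eta/8)$. So this event has probability at most $\eta$ when $d_2$ is small. ∎

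## 5. A minimiser and its second variation

Fix $d_0=\min(d_1,d_2,1)$ and the $C^2$ function $\chi(t)=1-(1-t/d_0)_+^3$. On $[0,1]$ we have $t\le\chi(t)\le1$ and $\chi(t)\lesssim t$. Also $\chi'\ge0$ and $\chi'+|\chi''|\lesssim1$. Define
$$J(E)=N\log(1+\mu(E))-\varepsilon\,\chi(\mathcal D(E)),\qquad I=\inf J\ge-\varepsilon .$$
Our goal is to show $I\ge0$ when $\varepsilon$ is a small absolute multiple of $\kappa$.

Suppose $E$ has mass $V\in[1/2,2]$, satisfies $\mathcal D(E)<d_0$, and has centre $0$. Put $\widetilde G=G+\int_EG_V$, so that $|\widetilde G|\lesssim1$. For a function $\phi$ on $\Sigma$, put $\dot V=\int_\Sigma\phi$ and
$$\begin{aligned}\ell(\phi)&=\int_\Sigma\widetilde G\phi,\qquad\qquad b(\phi)=\pi_L\Big(\int_\Sigma\phi\nabla G+\dot V\int_E\nabla G_V\Big),\\ T(\phi)&=\int_\Sigma\phi^2\partial_\nu G+2\dot V\int_\Sigma\phi\,G_V+\dot V^2\int_EG_{VV},\\ Q(\phi)&=\chi''\,\ell(\phi)^2+\chi'\big(T(\phi)-\langle M^{-1}b(\phi),b(\phi)\rangle\big).\end{aligned}$$
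Here $\pi_L$ is the orthogonal projection onto $L$, and $\chi',\chi''$ are evaluated at $\mathcal D(E)$.

Let $E_t$ be the image of $E$ under a flow with initial normal speed $\phi$. By Lemma 3.2 and the implicit function theorem, the centre is a $C^1$ function of $t$, and $\mathcal D''=D_{tt}-\langle M^{-1}D_{tz},D_{tz}\rangle$ with $D_{tz}=-b(\phi)$. Keeping the function $\widetilde G$ fixed, we obtain at $t=0$
$$(\chi\circ\mathcal D)'=\chi'\ell(\phi),\qquad(\chi\circ\mathcal D)''=\chi'\Big[\Big(\int_{E_t}\widetilde G\Big)''-\int_\Sigma\phi^2\partial_\nu G\Big]+Q(\phi).\tag{5.1}$$
If $\mathcal D(E)\ge d_0$, then $\chi'=\chi''=0$ and both derivatives vanish. In that case we set $Q=\ell=0$.

**Proposition 5.1.** *There is an absolute $\varepsilon_0>0$ with the following property. If $0<\varepsilon\le\varepsilon_0\kappa$ and $I<0$, then $J$ has a minimiser $E$ with $m(E)=1$ and $\mathbb E|x|^2<\infty$, and with centre $0$ if $\mathcal D(E)<d_0$. With $c=1+\mu(E)$ and $p=\mathbb E\nu$, it satisfies $\Phi\ge0$, the Poincaré inequality (4.3), and*
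$$\int_\Sigma(\partial_\xi G)^2\lesssim N^2,\tag{5.2}$$
$$N\operatorname{Var}(cx-\nu)\le-\frac{4\varepsilon}N\big[Q(1)+2Nc\,\chi'\ell(1)\big].\tag{5.3}$$

We prove these inequalities in smooth approximating domains and pass to the limit. No regularity theory in $\mathcal C$ itself is needed.

### Step 1. Smooth domains

If $\mathcal C=\mathbb R^n$, put $\mathcal C_j=\mathbb R^n$ and $v=0$. Otherwise let
$$\varphi(x)=\min\{a\cdot x:\ |a|=1,\ a\cdot x'\ge0\text{ for all }x'\in\mathcal C\}.$$
This function is concave and $1$-homogeneous. It is positive exactly on $\mathcal C$, where it equals $\operatorname{dist}(x,\partial\mathcal C)$. Fix $v$ with $\varphi(v)=1$ and an even mollifier $\eta$ supported in $B_{1/2}$. For $g\in\{\varphi,h\}$ put $g_j(x)=\int g(x-a/j)\eta(a)\,da$. Let $\mathcal C_j=\{\varphi_j>1/j\}$ and $w_j=h_j^\alpha$, with $w_j=w$ if $\alpha=0$.

For $x\in\overline{\mathcal C_j}$ and $x'\in\mathcal C$ we have
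$$g_j\le g,\qquad g_j(x+x')\ge g_j(x)+g(x'),\qquad(x-v/j)\cdot\nabla g_j\le g_j\le x\cdot\nabla g_j.\tag{5.4}$$
The first inequality is Jensen's, and the second follows from superadditivity of $g$. The second implies $x'\cdot\nabla g_j\ge g(x')$, which for $x'=x$ gives the last. The remaining one follows from $v-a\in\mathcal C$ and Euler's identity
$$x\cdot\nabla g_j-g_j=j^{-1}\int a\cdot\nabla g(x-a/j)\,\eta(a)\,da .$$

Thus $\mathcal C_j$ is smooth and convex, $\mathcal C_j+\mathcal C\subset\mathcal C_j$, and $w_j$ is smooth and positive on $\overline{\mathcal C_j}$. Each compact subset of $\mathcal C$ lies in $\mathcal C_j$ for large $j$. Also $w_j\le w$, and $w_j\to w$ locally uniformly.

For $E\subset\mathcal C_j$ we take $\Sigma=\partial^*E\cap\mathcal C_j$, use the weight $w_j$, and write $m_j$, $P_j$ and $V=m_j(E)$. We evaluate $\mathcal D$ on the density $f=1_Ew_j/w$. Formula (5.1) is unchanged.

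By (5.4), along $\partial\mathcal C_j$ the field $x$ points inward and $x-2v/j$ points weakly outward. So for bounded $E$ and Lipschitz $\psi\ge0$,
$$\int_\Sigma\psi\,x\cdot\nu\ge\int_E(N\psi+x\cdot\nabla\psi),\qquad\int_\Sigma(x-2v/j)\cdot\nu\le NV.\tag{5.5}$$
For bounded $E$ and $|y|<1$ we also have
$$\int_\Sigma(1+y\cdot\nu)\ge NW(y)V^{1-1/N}.\tag{5.6}$$

To prove (5.6), let $F\Subset\mathcal C_j$ be smooth. By (1.3) and (5.4), $m_j(F+tK_y)^{1/N}\ge m_j(F)^{1/N}+tW(y)$. Differentiating at $t=0$ gives
$$\int_{\partial F}\mathsf h(\nu)\ge NW(y)\,m_j(F)^{1-1/N},$$
where $\mathsf h$ is the support function of $K_y$. By strict approximation this holds for $F=E+tv$, and letting $t\downarrow0$ it holds for $F=E$. Now $\mathsf h(\nu)\le1+y\cdot\nu$ always, and $\mathsf h\le0$ on the outer normals of $\mathcal C_j$. This proves (5.6).

The case $y=0$ extends to unbounded sets by truncation. Letting $j\to\infty$, it also gives $\mu\ge0$ under our exact hypotheses on $w$.

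### Step 2. Approximate minimisers

Let $J_j$ be the functional $J$ computed in $(\mathcal C_j,w_j)$. For $\tau>0$ put
$$\Pi_\tau(E)=(\log V)^4+\tau\int_E\langle x\rangle,\qquad\langle x\rangle=\sqrt{1+r^2}.$$
By (5.6), $J_j\ge-\varepsilon$. A bound on $J_j+\Pi_\tau$ therefore controls $|\log V|$, $P_j$ and $\int_E\langle x\rangle$. This gives compactness of the densities in $L^1(m)$, both for fixed $j$ and as $j\to\infty$. In particular $J_j+\Pi_\tau$ has a minimiser $E_{j,\tau}$.

Let $I_\tau=\inf(J+\Pi_\tau)$, computed in $\mathcal C$. Testing with sets $F\cap\mathcal C_j$ gives $\limsup_j\min(J_j+\Pi_\tau)\le I_\tau$. Compactness and lower semicontinuity give $\liminf_jJ_j(E_{j,\tau})\ge I$. Moreover $I_\tau\to I$ as $\tau\to0$, because, by truncation and scaling, $I$ is approached by bounded sets of unit mass. So along a subsequence there are $\tau_j\to0$ and minimisers $E_j=E_{j,\tau_j}$ with
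$$J_j(E_j)\to I,\qquad V_j\to1,\qquad\tau_j\int_{E_j}\langle x\rangle\to0.$$
Put $c_j=P_j(E_j)/(NV_j)$. Since $I<0$, we may assume $c_j\to c$ with $0\le N(c-1)\le2\varepsilon$.

We claim that $E_j$ is bounded and $\sup_{E_j}\tau_j\langle x\rangle\to0$. Let $\omega(t)=m_j(E_j\setminus B_t)$. When $\omega(t)\le1/4$, minimality gives $P_j(E_j)\le P_j(E_j\cap B_t)+C_N\omega(t)$, where $C_N$ depends only on $N$. Combining this with the isoperimetric inequality for $E_j\setminus B_t$, we get
$$N\omega^{1-1/N}\le C_N\,\omega-2\omega'\quad\text{a.e.}$$
So there is $\omega_N>0$ such that $(\omega^{1/N})'\le-1/4$ whenever $0<\omega\le\omega_N$. Hence $\omega(t)=0$ for $t\ge4+\omega_N^{-1}\int_{E_j}\langle x\rangle$, which proves the claim.

### Step 3. The stability inequality

Apart from the perimeter term, $J_j+\Pi_{\tau_j}$ is locally Lipschitz in $L^1$ on subsets of a fixed ball. So $E_j$ is a $(\Lambda,r_0)$-minimiser of $P_j$, with constants that may depend on $j$.

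We use the regularity theorem for such minimisers, in a smooth domain with a smooth positive weight. It states that, outside a closed singular set, $\overline\Sigma$ is a $C^{1,s}$ hypersurface for some $s>0$, with boundary on $\partial\mathcal C_j$, which it meets orthogonally. The singular set is empty for $n\le3$ and $\mathcal H^{n-3}$-null for $n>3$. See [T] for the interior and [DM1, DM2], applied after flattening $\partial\mathcal C_j$, for the boundary. We use this theorem only qualitatively.

In Steps 3 and 4 we drop the index $j$ from $E_j,V_j,P_j,c_j$. If $\mathcal D<d_0$, we move the origin to the centre. Write
$$J_j+\Pi_{\tau_j}=N\log(P/N)-U,\qquad U=(N-1)\log V+\varepsilon\chi(\mathcal D)-\Pi_{\tau_j}.$$
Consider a flow preserving $\mathcal C_j$, supported away from the singular set, with velocity $\phi\nu$ on $\Sigma$. By (5.1) and Step 2,
$$U'=\int_\Sigma\gamma\phi,\qquad\gamma=\frac{N-1}V+\varepsilon\chi'\widetilde G+o(1).$$
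The error and its gradient tend to zero uniformly on $\overline E$ as $j\to\infty$.

Let $A$ be the shape operator and $H=\operatorname{tr}A+\partial_\nu\log w_j$. The first variation gives $H=cV\gamma$. Since $\gamma\in C^2$, Schauder theory shows that the regular part is $C^3$ up to the boundary. We also obtain
$$H=(N-1)c+O(\varepsilon)+o(1),\qquad\mathbb EH=(N-1)c+\frac\varepsilon N\chi'\ell(1)+o(1).\tag{5.7}$$

Keeping $cV\gamma$ fixed, the second variation formula with free boundary (see [CsR]) reads
$$\Big(P(E_t)-cV\!\int_{E_t}\!\gamma\Big)''=\int_\Sigma\Big[|\nabla^\Sigma\phi|^2-\big(|A|^2-\nabla^2\log w_j(\nu,\nu)+cV\partial_\nu\gamma\big)\phi^2\Big]-\int_{\partial\Sigma}\mathrm{II}(\nu,\nu)\phi^2 .$$
Here $\mathrm{II}\ge0$ is the second fundamental form of $\partial\mathcal C_j$. Concavity of $h_j$ gives $-\nabla^2\log w_j(\nu,\nu)\ge\alpha(\partial_\nu\log h_j)^2$. Put $a=|A|^2+\alpha(\partial_\nu\log h_j)^2$. Completing squares,
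$$a\ge|A-cI|^2+2cH-(N-1)c^2.\tag{5.8}$$
By (5.1),
$$U''=\Big(\int_{E_t}\gamma\Big)''-(N-1+o(1))\frac{\dot V^2}{V^2}+\varepsilon Q(\phi)-\varepsilon\chi'\int_\Sigma\phi^2\partial_\nu G .$$
Insert these formulas in $NP''/P-N(P'/P)^2-U''\ge0$ and divide by $N$. We obtain
$$\mathbb E[a\phi^2]+(\mathbb E[H\phi])^2\le\mathbb E|\nabla^\Sigma\phi|^2+N(N-1)c^2(\mathbb E\phi)^2-\frac\varepsilon NQ(\phi)+o(1)\,\mathbb E\phi^2.\tag{5.9}$$

The singular set is compact and $\mathcal H^{n-3}$-null, and $\mathcal H^{n-1}(\Sigma\cap B_t(x))\le C_jt^{n-1}$. So there are cutoffs vanishing near the singular set and converging to $1$ in $H^1(\Sigma)$, as in [SZ]. By Fatou's lemma, (5.9) extends to all bounded $\phi$ that are $C^1$ on the regular part and have $\nabla^\Sigma\phi\in L^2$. The choice $\phi=1$ shows $A\in L^2$, so the components of $\nu$ are admissible too.

### Step 4. Consequences

*The bound (5.2).* Let $\psi=(\partial_\xi G)^2$ and $\Omega_t=\{\psi>t\}\cap\mathcal C_j$. Apply the isoperimetric inequality to $E\setminus\Omega_t$ and use $P(E)-NV^{1-1/N}\lesssim1$. This gives
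$$P_j(E;\Omega_t)\lesssim1+N\,m_j(\Omega_t)+P_j(\Omega_t).$$
Integrate over $0<t<\sup\psi$ and use $w_j\le w$, (3.2) and (3.3):
$$\int_\Sigma\psi\lesssim\sup\psi+N\|\partial_\xi G\|_2^2+\|\partial_\xi G\|_2\,\|\nabla\partial_\xi G\|_2\lesssim N^2.$$

*The Poincaré inequality.* Let $\mathbb E\phi=0$, so that $\dot V=0$. Since $P\asymp N$, we have $\ell(\phi)^2+|T(\phi)|\lesssim N^2\mathbb E\phi^2$. By (5.2) and Cauchy–Schwarz,
$$|b(\phi)|^2=\sup_\xi\,(b(\phi)\cdot\xi)^2\lesssim N^3\,\mathbb E\phi^2 .$$
Lemma 3.2 now gives $|Q(\phi)|\lesssim N^2\mathbb E\phi^2$. By (5.7) and (5.8), $a\ge N/2-O(\varepsilon)-o(1)$. So for small $\varepsilon_0$ and large $j$, (5.9) gives (4.3) for all admissible $\phi$.

*The bound (5.3).* Put $\Delta=\mathbb EH-(N-1)c$. By (5.8),
$$\mathbb Ea+(\mathbb EH)^2\ge\mathbb E|A-cI|^2+N(N-1)c^2+2Nc\Delta.$$
So (5.9) with $\phi=1$, together with (5.7), gives
$$\mathbb E|A-cI|^2\le-\frac\varepsilon N\big[Q(1)+2Nc\,\chi'\ell(1)\big]+o(1).$$
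Applying (4.3) to the components of $cx-\nu$ gives $N\operatorname{Var}(cx-\nu)\le4\,\mathbb E|A-cI|^2$. This proves (5.3) for $E_j$, up to $o(1)$.

### Step 5. The limit

Translate $E_j$ along $L$ so that $\bar x_j:=\mathbb Ex$ is orthogonal to $L$. By convexity $\bar x_j\in\overline{\mathcal C}$, and (4.3) gives $\mathbb E|x-\bar x_j|^2\le4$. We may assume $p_j:=\mathbb E\nu\to p$. By (5.6), $\Phi\ge0$ for the limiting pair $(c,p)$.

Suppose $|\bar x_j|\to\infty$ along a subsequence, with $\bar x_j/|\bar x_j|\to e\in\overline{\mathcal C}\cap L^\perp$. The second inequality in (5.5) shows that $\bar x_j\cdot p_j$ is bounded above, so $e\cdot p\le0$. Lemma 4.1(b) then gives $\kappa\lesssim\varepsilon$. This is false for small $\varepsilon_0$.

Hence $\mathbb E|x|^2$ is bounded in $j$. The first inequality in (5.5), with $\psi=(1-(t/r)^N)_+$, gives
$$N\,m_j(E_j\setminus B_t)\le t^{-1}\int_\Sigma|x|^2 .$$
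So no mass escapes, and a subsequence of the densities converges in $L^1(m)$ to a set $E$ of unit mass. By lower semicontinuity $J(E)\le I$. Thus $E$ is a minimiser and $P_j(E_j)\to P(E)$.

By Reshetnyak's continuity theorem [AFP, Theorem 2.39], surface integrals of bounded continuous functions of $(x,\nu)$ converge. If $\mathcal D(E)<d_0$, the centres converge by uniqueness, and so do $M$, $\ell(1)$, $b(1)$ and $T(1)$. If $\mathcal D(E)\ge d_0$, then $\chi',\chi''\to0$, and the right side of (5.3) tends to $0$. Second moments and variances are lower semicontinuous. So all the assertions pass to the limit, and a final translation moves the centre to $0$. ∎

## 6. Proof of Theorem 1

Let $\varepsilon=\varepsilon_1\kappa$, where the absolute constant $\varepsilon_1\le\min(\varepsilon_0,d_2/2)$ will be chosen small. Suppose $I<0$, and let $E$ be given by Proposition 5.1. Since $J(E)<0$,
$$N\mu\le2\varepsilon\chi(\mathcal D)\le2\varepsilon.\tag{6.1}$$

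Flows of bounded $C^1$ fields $Z=\psi x$ or $Z=\psi\xi$ with bounded derivative preserve $\mathcal C$, and $w$ is smooth along their trajectories. So minimality of $E$ gives
$$\int_\Sigma\big(\operatorname{div}^\Sigma Z+Z\cdot\nabla\log w\big)=\int_\Sigma HZ\cdot\nu,\qquad H:=(N-1)c+\varepsilon c\chi'\widetilde G.\tag{6.2}$$
Here $Z\cdot\nabla\log w$ equals $\alpha\psi$ or $0$, respectively.

### Case 1: $\mathcal D(E)\ge d_0$

By (5.3), $cx=\nu+y$ almost everywhere on $\Sigma$, for a constant vector $y$. Translating along $L$, we may assume $y\perp L$. By (4.2) we have $y\ne0$, and by (4.1) we have $y\cdot p=0$.

Put $e=y/|y|$ and $s=(c^2r^2-1-|y|^2)/(2|y|)$, so that $s=e\cdot\nu$ on $\Sigma$. Apply (6.2) to $Z=\psi(s)x$, cut off away from the bounded set $\Sigma$. The result is
$$\mathbb E[(1-s^2)\psi'(s)]=(N-1)\,\mathbb E[s\psi(s)].$$
By Lemma 2.1, $e+y\in c\,\overline\Sigma$, so $e\in\overline{\mathcal C}$. Lemma 4.1(b) and (6.1) give $\kappa\lesssim\varepsilon$. This is a contradiction for small $\varepsilon_1$.

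### Case 2: $\mathcal D(E)<d_0$

Write $Y=Y_0$. Lemma 4.3 gives $Y\le1/4$. Note that
$$\int_\Sigma|\theta-\nu|^2\lesssim\int_\Sigma|cx-\nu|^2=cY.\tag{6.3}$$
We now estimate the terms on the right side of (5.3). At $V=1$,
$$NG_V=-(N+x\cdot\nabla)G,\qquad NG_{VV}=(N+x\cdot\nabla)(G-G_V).$$
For $\phi=1$ we have $\dot V=P=Nc$.

*The term $\ell(1)$.* By (1.2), $\ell(1)=\int_\Sigma G\,(1-cx\cdot\nu)$. Hence $\ell(1)^2\lesssim NY$.

*The term $T(1)$.* By (1.2),
$$T(1)=\int_\Sigma\Big[\partial_\nu G-2c\,(NG+rG_r)+c^2(2NG+rG_r)\,x\cdot\nu\Big].$$
The terms containing $NG$ cancel against $2Nc\,\ell(1)$. Therefore
$$\begin{aligned}T(1)+2Nc\,\ell(1)&=\int_\Sigma G_r\big[(1+c^2r^2)\,\theta\cdot\nu-2cr\big]\\&=\int_\Sigma G_r\Big[(1-cr)^2-\frac{1+c^2r^2}2|\theta-\nu|^2\Big]\ge-O(NY),\end{aligned}$$
by (3.2) and (6.3).

*The term $b(1)$.* Since the centre is $0$, we have $\int_\Sigma G\,\xi\cdot\nu=\int_E\partial_\xi G=0$. So (1.2) gives
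$$b(1)\cdot\xi=\int_\Sigma\xi\cdot\nabla^\Sigma G+\int_\Sigma\big((\nu-cx)\cdot\nabla G\big)\,\xi\cdot\nu .$$
By (6.2) with $Z=G\xi$, the first integral equals
$$\varepsilon c\chi'\int_\Sigma G^2\,\xi\cdot\nu=\varepsilon c\chi'\int(1_E-1_K)\,\partial_\xi(G^2)\,dm=O(N\mathcal A_0)=O(N\sqrt Y).$$
For the second integral, note that $|\nabla G|\,|\xi\cdot\nu|\le|\partial_\xi G|+O(N)|\theta-\nu|$. By (5.2), (6.3) and $Y\le1$, this function has norm $O(N)$ in $L^2(\Sigma)$. So the second integral is also $O(N\sqrt Y)$. Since $\xi$ is arbitrary, Lemma 3.2 gives $\langle M^{-1}b(1),b(1)\rangle\lesssim NY$.

Inserting the three estimates in (5.3), we obtain
$$X:=N\operatorname{Var}(cx-\nu)\lesssim\varepsilon Y.\tag{6.4}$$

Write $\mathbb E(cx-\nu)=cz+y$ with $z\in L$ and $y\perp L$. Then
$$Y=Y_z+Nc^2|z|^2,\qquad Y_z=X+N|y|^2.$$
In particular $|y|,|z|\le1/(2\sqrt N)$.

*Control of $z$.* The marginal of $m|_K$ in a direction of $L$ has density proportional to $(1-t^2)^{(N-1)/2}$. The quantity $m(K\setminus(K+z))$ is the mass that this marginal gives to $[-|z|/2,|z|/2]$, so it is $\gtrsim\sqrt N|z|$. Since $D_0\le D_z$, (4.2) gives
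$$N|z|^2\lesssim(\mathcal A_0+\mathcal A_z)^2\lesssim D_z\lesssim Y_z .$$
Hence $Y\lesssim X+N|y|^2$.

*Control of $y$.* Apply Lemmas 4.1(a) and 4.2 to $E-z$, which has the same $c$ and $p$ as $E$. This gives $\kappa N|y|^2\lesssim N\mu+X$. By (6.1) and (4.2), $N\mu\lesssim\varepsilon Y$.

Combining these bounds with (6.4) and $\kappa\le1$,
$$\kappa Y\lesssim X+\kappa N|y|^2\lesssim\varepsilon Y=\varepsilon_1\kappa Y.$$
For small $\varepsilon_1$ this forces $Y=0$. Then $\mathcal D(E)=0$ and $J(E)\ge0$, a contradiction.

### Conclusion

We have shown $I\ge0$. So every set satisfies
$$N\mu\ge\varepsilon_1\kappa\,\chi(\mathcal D)\ge\varepsilon_1\kappa\,\mathcal D .$$
Choose $z\in L$ with $D_z=\mathcal D$. By Lemma 3.1,
$$\mathcal A_z^2+\beta_z^2\lesssim\mu+\mathcal D\lesssim\frac N\kappa\,\mu .\qquad∎$$

## 7. Examples

**Spectral gap.** Let $L=\{0\}$, and let $\lambda$ be the Neumann spectral gap of $\sigma$. For $s=e\cdot\theta$ we have $\lambda\operatorname{Var}_\sigma s\le\int(1-s^2)\,d\sigma\le1-\operatorname{Var}_\sigma s$. Hence $\kappa_0\ge1-N/(\lambda+1)$.

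**Half-spaces, orthants and monomial weights.** Let $\mathcal C=(0,\infty)^k\times\mathbb R^{n-k}$, and let $w$ be proportional to $x_1^{\alpha_1}\cdots x_k^{\alpha_k}$ with $\alpha_i\ge0$. Let $Z$ have density proportional to $w\exp(-r^2/2)$ on $\mathcal C$. Its direction has law $\sigma$ and is independent of $|Z|$, whose second moment is $N$. So $N\operatorname{Var}_\sigma(e\cdot\theta)$ is at most the variance of $e\cdot Z$. The coordinates $Z_1,\dots,Z_k$ are independent chi variables, each of variance at most $1/2$. Thus $\kappa_0\ge1/2$, and Theorem 1 holds with constant $O(N)$, uniformly in the exponents.

**Planar sectors.** Let $n=2$, let $w$ be constant, and let $\mathcal C$ have opening $\pi-\eta$ about the second axis, with $\eta>0$ small. For $e=(e_1,e_2)$,
$$1-2\operatorname{Var}_\sigma(e\cdot\theta)=e_1^2\,\frac{\sin\eta}{\pi-\eta}+e_2^2\,(1-2\operatorname{Var}_\sigma\theta_2)\asymp\eta+e_2^2 .$$
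The function $R$ is smooth in $(\eta,y)$ and depends only on $y_2$ when $\eta=0$. So $\partial_t^3R(te)=O(\eta+e_2^2)$, and $R(te)\gtrsim\eta t^2$ for $t$ below an absolute constant. With (2.2) this gives $\kappa\asymp\eta$, and hence $S\asymp1/\eta$. The blow-up rate in the half-disc example of [FI] is therefore exact.
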